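# Correlation functions of all orders for spectral determinants of quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The paper treats quantum graphs obtained by refining a fixed mixing Markov process of constant degree, with Fourier scattering at the vertices. Every even moment of the spectral determinant, and the corresponding correlation function on the scale of the mean level spacing, is proved to equal the random matrix value times a product over periodic orbits, up to a power-saving error. Only the edge phases are averaged. At second order the product is Tanner's constant, and his prediction for the variance of individual secular coefficients is proved for these graphs in every degree.

## 1. Introduction

Quantum graphs (Kottos and Smilansky 1999) allow a fixed chaotic system to be compared with random matrix theory in a finite-dimensional setting. The quantity studied here is the spectral determinant
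$$Z(z)=\det(1-zU)=\sum_{n=0}^N a_nz^n$$
of the unitary propagator of a graph with $N$ edges. For the circular unitary ensemble (CUE), $\mathbb E|a_n|^2=1$ (Haake et al 1996), and $\mathbb E|Z(1)|^{2k}$ grows like $N^{k^2}$ (Keating and Snaith 2000).

For a graph with classical transition matrix $T$, Tanner (2002) obtained
$$\sum_n \mathbb E|a_n|^2z^n\approx\frac{\det(1-z^2T^{(1)})}{\det(1-zT)},\qquad T^{(1)}_{yx}=T_{yx}^2 .$$
He used a diagonal approximation valid for $n=O(\log N)$, and extrapolated to a constant variance for $n$ proportional to $N$. Band, Harrison and Sepanski (2019) evaluated the diagonal contribution for $q$-nary graphs. Harrison and Hudgins (2022) found an exact pseudo-orbit formula for binary graphs and recovered the constant from a count of self-intersections. These results all concern second moments.

It will be shown that, for the graphs of section 2 and every integer $k\ge1$,
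$$\mathbb E|Z(1)|^{2k}=\alpha_k\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}\;N^{k^2}\,\bigl(1+O(N^{-c})\bigr),\tag{1}$$
with $\alpha_k$ the periodic orbit product (10). This is the analogue, for deterministic graphs of fixed degree, of the Keating–Snaith conjecture for the Riemann zeta function. The class contains Tanner's binary graphs and his sawtooth graphs in their Fourier quantisation. Unequal transition probabilities are not covered.

The graph contains many copies of the fast Fourier transform network. Section 3 shows that each copy acts like a Haar unitary matrix, whatever the rest of the graph does. Section 4 uses this to derive a classical transport equation under the weight $|Z|^{2k}$, which carries the diagonal approximation up to the Heisenberg time.

The use of dual pairs for such averages follows Nonnenmacher and Zirnbauer (2002). Proposition 1 is a quantum relative of mixing estimates for the Thorp shuffle (Morris 2008, OpenAI 2026), and its division into path counting and a recursion on rows and columns was prompted by that problem. No result on the shuffle is used.

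## 2. Quantum graphs and their unitary stochastic ensembles

Fix a directed graph $\mathcal G_0$ with $p$ vertices and primitive adjacency matrix. Each vertex has $q\ge2$ incoming and $q$ outgoing edges, numbered by $\mathrm{in}(e),\mathrm{out}(e)\in\mathbb Z_q$. A *word* is a path in $\mathcal G_0$.

The $l$-th refinement has the $N=pq^l$ words of length $l$ as edges and the words of length $l-1$ as vertices. Its nonzero scattering amplitudes are
$$S_{yx}=q^{-1/2}\exp\bigl(2\pi i\,\mathrm{in}(e_0)\,\mathrm{out}(e_l)/q\bigr),\qquad x=e_0\dots e_{l-1},\quad y=e_1\dots e_l .$$
Put $U=DS$, where $D=\mathrm{diag}(d_x)$ has independent uniform phases. The average $\mathbb E$ equals the wavenumber average for rationally independent edge lengths. The nonzero spectrum of $T_{yx}=|S_{yx}|^2$ does not depend on $l$.

Constants $c,C>0$ may depend on $\mathcal G_0$ and $k$, and $l$ is large. The trace and Hilbert–Schmidt norms are written $\|\cdot\|_1$ and $\|\cdot\|_2$.

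**Blocks.** Let $t=\lfloor\delta_0l\rfloor$ and $Q=q^t$, with $\delta_0>0$ a sufficiently small constant. A *block* is a word $w$ of length $l-t$. Its layers are the sets of edges
$$Y_i=\{uwv:\ |u|=t-i,\ |v|=i\},\qquad 0\le i\le t .$$
Write $[v]$ for the set of edges beginning with $v$. The sets $[w]=Y_t$ partition the edges, and each consists of $q$ *parts* $[we]$.

A block is *bad* if it has a period at most $t$. There are $O(Q)$ bad blocks. A good block has disjoint layers. Labelling $u$ by in-numbers and $v$ by out-numbers, propagation through it is given by
$$B=D_tF_tD_{t-1}\cdots F_1D_0\quad\text{on }(\mathbb C^q)^{\otimes t}.\tag{2}$$
Here $F_i$ is the Fourier matrix on the $i$-th factor and the $D_i$ are independent phase matrices. Each input is joined to each output by exactly one path.

Let $G=(1-zU)^{-1}$, with $|z|<1$. Taking a Schur complement gives
$$Z=Z_w\det(1-BW),\qquad G_{[w][w]}=(1-BW)^{-1},\qquad (Ge_x)_{[w]}=(1-BW)^{-1}Bu,\tag{3}$$
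the last for $x$ outside the layers. The factor $Z_w$ is $Z$ with the phases of the block set to zero. The quantities $Z_w,W,u$ do not depend on $B$. The matrix $W$ is $z^t$ times the scattering matrix of the rest of the graph, so it is a contraction. At $z=1$ the first identity holds almost surely, with $W$ unitary.

**The backward walk.** From $w_{s-1}$, prepend a uniformly chosen admissible letter and delete the last letter to obtain $w_s$. This walk on the $N/Q$ blocks is doubly stochastic. After $s\le l-t$ steps it is uniform on $q^s$ blocks. After a suitable number $L=O(l)$ of steps, each block has probability $(Q/N)(1+O(1/N))$.

Let $\mathcal E$ be the set of blocks from which the walk meets a bad block at some time $0,\dots,L$ with probability above $1/Q$. It contains the bad blocks, and $|\mathcal E|\le Q^3$ by Markov's inequality.

## 3. The correlation functions for a single block

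### 3.1 Comparison with the CUE

Let $\mathcal F=\bigoplus_n\mathcal F_n$ be the exterior algebra of $\mathbb C^Q\otimes\mathbb C^k$. It describes fermions with $Q$ sites and $k$ flavours, with annihilation operators $\mathsf c_{x\varphi}$. Let $\Gamma(X)$ be the operator induced by $X\otimes1$, so that $\det(1-X)^k=\operatorname{Tr}\Gamma(-X)$. Define
$$\mathcal A(X)=\mathbb E\,\Gamma(B)X\Gamma(B)^*,$$
and let $\mathcal A_H$ be the same average over Haar measure on $U(Q)$.

Since $\mathcal F^*\cong\mathcal F\otimes\det^{-k}$, skew Howe duality (Howe 1995) gives
$$\bigoplus_n\operatorname{End}\mathcal F_n=\bigoplus_\lambda R_\lambda\otimes V_\lambda .$$
The $R_\lambda$ are the irreducible representations of $U(Q)$ with $|\lambda_i|\le k$ and $\sum\lambda_i=0$. The $V_\lambda$ are inequivalent irreducible representations of $U(2k)$, and $\sum\dim V_\lambda\le Q^C$ by Weyl's formula. Operators commuting with all site occupations form the subspace $(\Lambda^k\mathbb C^{2k})^{\otimes Q}$, on which $U(2k)$ acts diagonally. The map $\mathcal A$ is supported there.

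Call $|\lambda|=\sum\max(\lambda_i,0)$ the *level*. A comparison of weights shows that $R_\lambda$ first occurs at $n=|\lambda|$, with multiplicity at most $k^{2|\lambda|}$. The rest of $V_\lambda$ is generated by the $k^2$ commuting elements of $\mathfrak{gl}_{2k}$ that raise $n$. Hence the multiplicity in $\operatorname{End}\mathcal F_n$ is at most $k^{2|\lambda|}(n+1)^{k^2-1}$.

We have $\mathcal A=\bigoplus A_\lambda\otimes1$ with $A_\lambda=\mathbb ER_\lambda(B)$, and $\mathcal A_H$ is the term $\lambda=0$.

The Fourier vertices supply a symmetry. The law of $B$ is unchanged if one adds $1$ to the $i$-th digit of all outputs with prescribed first $i-1$ digits. Indeed, this multiplies some entries of $D_{i-1}$ by roots of unity and permutes later phases. These symmetries act transitively on the outputs. The same holds for inputs, with the digits reversed.

**Proposition 1.** *For large $t$,*
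$$\sum_{|\lambda|=j}\|A_\lambda\|_1\le Q^{-j/200}\quad(1\le j\le Q^{2/3}),\qquad \sum_{|\lambda|>Q^{2/3}}\dim V_\lambda\,\|A_\lambda\|_1\le e^{-\sqrt Q}.$$

*Proof. Step 1: low levels.* Expand $\Gamma(B)=\sum_\mu d^\mu K_\mu$. The exponent $\mu$ is a flow, that is, a sum of paths through the network. Writing $\mathrm{Ad}K(X)=KXK^*$, we have $\mathcal A=\sum_\mu\mathrm{Ad}K_\mu$. For the path $\pi$ from $x$ to $y$, put
$$\pi\cdot K=Q^{-1/2}\sum_\varphi\mathsf c^*_{y\varphi}K\mathsf c_{x\varphi}.$$
These operations commute. If $\pi$ shares no vertex with $\mu$, then $K_{\mu+\pi}=\pi\cdot K_\mu$ up to a phase.

On $\operatorname{End}\mathcal F_j$ consider
$$\sum_{r=0}^j\frac{(-1)^r}{r!}\sum_{\pi_1,\dots,\pi_r,\,\mu}\mathrm{Ad}(\pi_1\cdots\pi_r\cdot K_\mu),\tag{4}$$
where $\mu$ carries $j'=j-r$ particles. Each term with $r\ge1$ has range in the span of the operators $\sum_y\mathsf c^*_{y\varphi}X\mathsf c_{y\varphi'}$, $X\in\operatorname{End}\mathcal F_{j-1}$. That span contains only levels below $j$. Thus (4) and $\mathcal A$ have the same projection onto level $j$.

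Call a path isolated if it shares no vertex with the rest of the configuration. Moving an isolated path between $\mu$ and the list changes only the sign. So (4) equals $\sum(-1)^r\mathcal B_r$, where $\mathcal B_r$ includes the factor $1/r!$ and only configurations without isolated paths.

For basis states $\mathsf a,\mathsf b$ put $\varrho(\mathsf a,\mathsf b)=\langle\mathsf b|\mathcal B_r(|\mathsf a\rangle\langle\mathsf a|)|\mathsf b\rangle$. At most $k^j$ states have given site occupations, so Cauchy–Schwarz gives $\|\mathcal B_r\|_2^2\le k^{2j}\sum\varrho^2$. Hadamard's inequality bounds the squared entries of $\Gamma(B)$ on $\mathcal F_{j'}$ by $(j/Q)^{j'}$. Therefore
$$\max\varrho\le\frac{k^rj^{2r}}{r!Q^r}\Bigl(\frac jQ\Bigr)^{j'}\le\Bigl(\frac{Cj}Q\Bigr)^j,\qquad 
\sum\varrho\le\frac{k^{2r}Q^r}{r!}\binom{kQ}{j'}P_*\le\Bigl(\frac{CQ}j\Bigr)^jP_* .$$
Here $P_*$ is the probability of having no isolated path when the $\pi_i$ are independent uniform paths and $\mu$ independently has law $\|K_\mu\|_2^2/\binom{kQ}{j'}$.

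Let $\kappa$ be the sum of the flow of $\mu$ over vertices carrying at least two particles. In each layer the occupations are those of a uniform $j'$-subset of the $kQ$ states. If $\kappa\ge jt/10$, then in some layer at least $j/20$ particles, sampled in turn, land on a vertex already used. This has probability at most $t2^j(CQ^{-1/3})^{j/20}$.

If $\kappa<jt/10$, each singly used vertex contributes $q^{-1/2}$ to the norm of $K_\mu$, so $\|K_\mu\|_2^2\le k^jQ^{-j'+j/10}$. Independent uniform paths produce $\mu$ with probability at least $j'!\,k^{-j'}Q^{-2j'}$. On this event the law of $\mu$ is thus at most $C^jQ^{j/10}$ times the law for independent paths.

Among $j$ independent paths with none isolated, either half touch an earlier path or half touch a later one. A uniform path touches a given one with probability at most $tq/Q$. The event therefore has probability at most $2^{j+1}(tqQ^{-1/3})^{j/2}$. Altogether $P_*\le(Ct)^jQ^{-j/60}$.

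The range of $\mathcal A$ is fixed by the output symmetries. List $j$ occupied sites lexicographically, and record for each consecutive pair the position and size of their first difference. These data determine the orbit under the symmetries. Hence $\mathcal A$ has rank at most $k^{2j}(qt+1)^j$ on $\operatorname{End}\mathcal F_j$. Its level-$j$ part has trace norm at most $(Ct)^jQ^{-j/120}$, which proves the first bound.

*Step 2: operator norms.* Let $\gamma_t\le1$ be maximal with $\|A_\lambda\|\le e^{-\gamma_t|\lambda|}$ for all $\lambda$. If $\|A_\lambda v\|=\|v\|\ne0$, then $R_\lambda(B)v$ does not depend on the phases. So $v$ is fixed by the diagonal unitaries and their conjugates by $B$. These generate $U(Q)$ because $B$ has no zero entry, and thus $\lambda=0$. Hence $\gamma_t>0$.

Split $t=t'+t''$ as evenly as possible. The sites form a grid, and $\mathcal A=\mathcal A'\mathcal A''$, with independent networks of depth $t'$ on the rows and depth $t''$ on the columns. Let $j=|\lambda|>Q^{2/3}$ and $J=j/t^2$. Let $P_\lambda$ project onto $R_\lambda\otimes V_\lambda$, and let $P'$, $P''$ project onto total row level, respectively total column level, at most $J$. We claim that for large $t$
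$$\|P_\lambda P'P''\|\le\varepsilon_1:=e^{-j/13k}.\tag{5}$$

Within a row, Schur's lemma gives $P_{\lambda'}\le\dim V_{\lambda'}\int_{U(2k)}g\Pi g^*dg$, where $\Pi$ projects onto particle number $|\lambda'|$. Consequently $P'\le\int|\xi\rangle\langle\xi|\,d\xi$ for a measure of mass at most $\exp(Ct(\sqrt Q+J))=e^{o(j)}$.

Each $\xi$ here is a product of unit vectors over the sites. Apart from at most $J$ sites, its factors in row $a$ equal one vector $u_a$ in the $U(2k)$-orbit of the empty site. The same holds for $P''$, so
$$\|P_\lambda P'P''\|^2\le\iint|\langle\xi,P_\lambda\xi'\rangle|^2d\xi\,d\xi' .$$

The character formula gives $|\langle\xi,P_\lambda\xi'\rangle|\le\dim V_\lambda\max_g|\langle\xi,g\xi'\rangle|$. Suppose this maximum exceeds $e^{-j/12k}$, and let $v_b$ be the column vectors of a maximising $g\xi'$. Then $\sum_{a,b}(1-|\langle u_a,v_b\rangle|^2)\le j/6k+2J$. For the best column $b$,
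$$\sum_x\bigl(1-|\langle\xi_x,v_b\rangle|^2\bigr)\le j/6k+3J\le j/4k .$$
A vector equal to $v_b$ at all but $d$ sites has level at most $kd$, since the level is $U(2k)$-invariant. Chernoff's bound now gives $\|P_\lambda\xi\|^2\le e^{-j/k+(e-1)j/4k}\le e^{-j/2k}$. This proves (5).

Put $\theta=\exp(-J\min(\gamma_{t'},\gamma_{t''}))$. For a unit vector $v$ of type $\lambda$, write $\mathcal A''v=v_1+v_2$ with $v_1=P''\mathcal A''v$. Then $\|v_1\|^2+\theta^{-2}\|v_2\|^2\le1$, and
$$\|\mathcal Av\|^2\le\theta^2\|v_1+v_2\|^2+(1-\theta^2)(\varepsilon_1+\|v_2\|)^2\le\theta^2+3\varepsilon_1(1-\theta^2)\le\theta,$$
because $6\varepsilon_1\le\theta$. With Step 1, this gives $\gamma_t\ge\min(\gamma_{t'},\gamma_{t''})/2t^2$ for large $t$. Hence $\gamma_t\ge e^{-C\log^2(2t)}$.

*Step 3: trace norms.* Fix $C_0$ with $1+\sum\dim V_\lambda\le Q^{C_0}$ for all $t$. Let $r_t\ge1$ be the least exponent with $\operatorname{Tr}|\mathcal A|^{r_t}\le Q^{C_0}$. It is finite because $\gamma_t>0$.

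For $r=\max(r_{t'},r_{t''})$, Hölder's inequality gives
$$\operatorname{Tr}|\mathcal A|^{r/2}\le\bigl(\operatorname{Tr}|\mathcal A'|^r\operatorname{Tr}|\mathcal A''|^r\bigr)^{1/2}\le e^{Ct\sqrt Q}.$$
Put $\tilde r=\max(1,3r/4)\ge r/2+1/4$. Levels above $Q^{2/3}$ contribute to $\operatorname{Tr}|\mathcal A|^{\tilde r}$ at most
$$\exp\bigl(Ct\sqrt Q-\gamma_tQ^{2/3}/4\bigr)\le e^{-\sqrt Q},$$
once $t$ exceeds a threshold independent of $r$. Together with Step 1 this shows $r_t\le\tilde r$. So $r_t=1$ eventually, and the last display is then the second bound. ∎

Take a singular value decomposition $\mathcal A-\mathcal A_H=\sum s_i|\xi_i'\rangle\langle\xi_i|$. We may choose each pair $\xi_i,\xi_i'$ in one copy of some $R_\lambda$, with level $j_i$ and particle number $n_i$. For $n\ge1$ and fixed $J$,
$$\sum_{n_i\le n}s_i\le Cn^{k^2}Q^{-1/200},\qquad\sum_{j_i>J}s_i\le C_JQ^{k^2-J/200}.\tag{6}$$

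For operators $M,\tilde M$ on $\mathcal F$, the average of $\operatorname{Tr}(\Gamma(B)M)\overline{\operatorname{Tr}(\Gamma(B)\tilde M)}$ is the trace of the map $X\mapsto\mathcal A(MX\tilde M^*)$. It therefore differs from its Haar value by at most
$$\sum_is_i\|\xi_i^*M\|_2\,\|\tilde M\xi_i'^*\|_2 .\tag{7}$$

### 3.2 A block in an arbitrary environment

Let $W$ be a contraction, $f=\det(1-BW)^k$ and $\Phi=\mathbb E|f|^2$. For a function $H\ge0$ of the output occupations, define
$$\langle H\rangle_W=\Phi^{-1}\mathbb E\bigl|\operatorname{Tr}\Gamma(B)\Gamma(-W)\sqrt H\bigr|^2 .$$
This is the mean of $H$ over the monomials of $f$, weighted by their squared moduli. Let $n$ be the total output occupation, and $n_I$ the occupation of a set $I$ of $Q/q$ outputs. Put
$$R(W)=\frac{k^2}{Q\Phi}\,\mathbb E|f|^2\|(1-BW)^{-1}-1\|_2^2 .$$

**Proposition 2.** *There is $\epsilon=Q^{-c}\ge1/Q$ such that, uniformly in $W$:*

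(a) *for every $u$, the vector $\psi=f\,(1-BW)^{-1}Bu$ satisfies $\mathbb E\|\psi_I\|^2=(1/q+O(\epsilon))\,\mathbb E\|\psi\|^2$;*

(b) *$R\asymp\langle n\rangle_W$ and $|R-\langle n\rangle_W|\le C\epsilon\langle n\rangle_W+C\langle n\rangle_W^2/Q$;*

(c) *$\langle(qn_I-n)^2\rangle_W\le C\epsilon Q\langle n\rangle_W$.*

*Proof. Haar averages.* Theorem 1 of Fyodorov and Khoruzhenko (2007), after a change of variables, states
$$\int\det(1-BW)^k\,\overline{\det(1-B\tilde W)^k}\,dB=c_Q\int_{[0,1]^k}\prod_i\det(1-\tau_i+\tau_i\tilde W^*W)\prod_{i<j}(\tau_i-\tau_j)^2d\tau,\tag{8}$$
with $c_Q\asymp Q^{k^2}$. Let $\{\cdot\}$ denote the normalised $\tau$-average at $\tilde W=W$. Put
$$\Delta=1-W^*W,\qquad m=1+\operatorname{tr}\Delta,\qquad K_i=1-\tau_i\Delta,\qquad\tilde K_i=1-\tau_i(1-WW^*).$$
We have $\|K_i^{-1}\|\det K_i\le e^{-\tau_i(m-2)}$, and $\det K_i\ge e^{-2\tau_im}$ for $\tau_i\le1/2$. Hence
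$$\Phi\asymp(Q/m)^{k^2},\qquad\vartheta:=\Bigl\{\sum\tau_i\Bigr\}\asymp\frac1m,\qquad\{\tau_i^a\|K_i^{-1}\|\}\le Cm^{-a}\quad(a=1,2).$$

Let $\partial_X$ denote differentiation of $W$ in the direction $X$. Then (8) gives
$$\frac{\mathbb E|\partial_Xf|^2}\Phi=\Bigl\{\sum_i\tau_i(1-\tau_i)\operatorname{tr}(K_i^{-1}X^*\tilde K_i^{-1}X)+\Bigl|\sum_i\tau_i\operatorname{tr}(K_i^{-1}W^*X)\Bigr|^2\Bigr\},\tag{9}$$
$$\langle n\rangle_W=\Bigl\{\sum_i\tau_i\operatorname{tr}(K_i^{-1}W^*W)\Bigr\}=(\vartheta+O(m^{-2}))\|W\|_2^2\asymp\|W\|_2^2/m .$$

For $X=ue_y^*$ we have $\partial_Xf=-k\psi_y$. Use $0\le K_i^{-1}-1\le\tau_i\|K_i^{-1}\|\Delta$, $W^*W\le K_i$ and $(1-\tau_i)\tilde K_i^{-1}\le1$ in (9). For any set $I'$ of outputs this yields $k^2\mathbb E\|\psi_{I'}\|^2/\Phi=\sigma_u(|I'|+O(1))$, where
$$\sigma_u=\Bigl\{\sum_i\tau_i(1-\tau_i)u^*\tilde K_i^{-1}u\Bigr\}=(\vartheta+O(m^{-2}))\|u\|^2,\qquad\sigma_u\asymp\|u\|^2/m .$$
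This proves (a). Summing over $u=We_x$ proves (b), since $1/m=(1+\|W\|_2^2/m)/(Q+1)$.

For (c), take $X=W(q1_I-1)$. Since $K_i^{-1}W^*W=1-(1-\tau_i)\Delta K_i^{-1}$, the last trace in (9) is at most $C\min(m,\|K_i^{-1}\|\,\|W\|_2^2)$ in modulus. Thus (9) is at most $C\|W\|_2^2/m$.

*Transfer to the network.* We apply (7) with $\tilde M=M$ to three operators, each with an associated size $\Theta$:

- $M=\Gamma(-W)$, with $\Theta=1$;
- $M=\Gamma(-W)\sqrt H$, where $0\le H\le n$, with $\Theta=\|W\|_2^2/m$;
- $M=\sum_\varphi\mathsf c^*_\varphi(u)\Gamma(-W)\mathsf c_{y\varphi}$, which represents $k\psi_y$, with $\Theta=\|u\|^2/m$.

It suffices to bound (7) by $C\epsilon(Q/m)^{k^2}\Theta$. For (c) one takes $H=(qn_I-n)^2/(q^2kQ)$.

The operators $\xi_i,\xi_i'$ are fixed by diagonal unitaries and by a transitive permutation group. So the one-particle densities of $\xi_i\xi_i^*$ and $\xi_i'^*\xi_i'$, summed over flavours, equal $n_i/Q$ times the identity. Also, $n\Gamma(X)$ is bounded on $\mathcal F_n$ by the one-body operator of $X$ when $0\le X\le1$. The product of norms in (7) is therefore at most $1$ in the first case, and at most $C(n_im/Q)\Theta$ in the other two.

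Let $n_0=Q^{1+\delta}/m$, with $\delta=1/(400(k^2+1))$. By (6), the terms with $n_i\le n_0$ have relative size $O(Q^{-1/400})$. The same holds for the terms with $j_i>J$, if $J$ is a large constant.

For each remaining term, let $\zeta$ be one of $\xi_i$, $\xi_i'^*$, $\mathsf c_{y\varphi}\xi_i'^*$. Its $U(Q)$-orbit spans a space of dimension at most $Q^{2J+1}$. Summing over an orthonormal basis of that space bounds $\zeta\zeta^*$ by an invariant positive operator of trace at most $Q^{2J+1}$.

In every sector of fixed flavour numbers, some flavour has $a\ge(n_i-1)/k$ particles. The reduction of an invariant operator to $\Lambda^a\mathbb C^Q$ is scalar. Maclaurin's inequality thus gives
$$\|\Gamma(W)\zeta\|_2^2\le Q^{2J+1}\bigl(\|W\|_2^2/Q\bigr)^{(n_i-1)/k}\le\|W\|_2^2\,e^{-cQ^\delta},$$
and likewise for $W^*$. Here $n_0<n_i\le kQ$ was used. These terms are smaller than required. ∎

## 4. Asymptotic results for chaotic graphs

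Let $o$ run over the primitive periodic orbits of $\mathcal G_0$, with lengths $|o|$. Let $\det'$ omit the simple zero eigenvalue. Define
$$\alpha_k=\det{}'(1-T)^{-k^2}\prod_o\Bigl[(1-q^{-|o|})^{k^2}\sum_{a=0}^k\binom ka^2q^{-a|o|}\Bigr].\tag{10}$$
In particular, $\alpha_1=\det(1-T^{(1)})/\det'(1-T)$ is Tanner's constant.

**Theorem 1.** *For each $k\ge1$ there is $c>0$ such that, uniformly for bounded real $\theta_1,\dots,\theta_{2k}$,*
$$\mathbb E\prod_{j=1}^kZ(e^{i\theta_j/N})\overline{Z(e^{i\theta_{k+j}/N})}=\alpha_k\,\mathbb E_{\mathrm{CUE}(N)}\prod_{j=1}^kZ(e^{i\theta_j/N})\overline{Z(e^{i\theta_{k+j}/N})}+O(N^{k^2-c}).$$

Setting all $\theta_j=0$ and inserting the CUE moments of Keating and Snaith gives (1).

**Theorem 2.** *$\mathbb E|a_n|^2\to\alpha_1$, uniformly for $n/N$ in compact subsets of $(0,1)$.*

Write $Z(z)^k=\sum_\mu b_\mu z^{|\mu|}d^\mu$. The exponents satisfy $0\le\mu_x\le k$ and are conserved at vertices. Put
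$$v_n=\sum_{|\mu|=n}|b_\mu|^2,\qquad\mathcal P(\eta)=\mathbb E|Z(e^{-\eta/2})|^{2k}=\sum_nv_ne^{-\eta n}.$$

### 4.1 The diagonal approximation

The diagonal generating function is
$$\sum_nv_n^{\rm d}\rho^n=\prod_o\sum_a\binom ka^2(\rho/q)^{a|o|}.\tag{11}$$
It equals $\det(1-\rho T)^{-k^2}$ times a function analytic in $|\rho|<\sqrt q$. At $\rho=e^{-\eta}$ it is therefore $\alpha_k\eta^{-k^2}(1+O(\eta))$, and $v_n^{\rm d}=O(n^{k^2-1})$.

**Lemma 1.** *There is $c>0$, independent of $\delta_0$, such that $|v_n-v_n^{\rm d}|\le N^{-c}$ for $n\le N^c$.*

*Proof.* Expand the periodic orbit product for $Z^k$. The terms are multisets $\omega$ of primitive orbits of total length $n$, with amplitudes of modulus $\beta(\omega)q^{-n/2}$, where $\beta(\omega)=\prod_o\binom k{\omega_o}$. Call $\omega'\ne\omega$ a partner of $\omega$ if it has the same edge occupations $\mu$. Then
$$|v_n-v_n^{\rm d}|\le\sum_\omega\beta(\omega)^2q^{-n}\,\#\{\text{partners of }\omega\}.$$

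Put $g=\lfloor l/5\rfloor$, and call an orbit short if its length is at most $g$. Short orbits are simple cycles of the refined graph. A word of length $2g$ with two periods at most $g$ has their greatest common divisor as a period (Fine and Wilf 1965). Hence a path of length at most $2g$ meets at most one short orbit.

A *branch point* is a vertex with two distinct occupied outgoing edges. An orbit avoiding branch points is a component of the support of $\mu$, and so is determined by $\mu$. Partners therefore require branch points. Each branch point is visited by a long orbit.

Choose a maximal set of visits of long orbits to branch points, with any two on the same copy of an orbit at least $g$ steps apart. Let $s\ge1$ be its size. At most $s$ distinct short orbits contain branch points. So at most $(3+k)gs$ steps lie among the $g$ steps following a branch point. The number of such steps depends only on $\mu$.

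Cut each long orbit of a partner into pieces, starting at a branch point. End a piece at the first branch point reached after at least $g$ steps, or when the orbit closes. There are at most $2(3+k)s$ pieces. A path of length at most $g$ is determined by its length and end vertices, and the rest of a piece is forced. The short orbits are then determined by $\mu$. Thus there are at most $n^{Cs}$ partners.

Now represent $\omega$ by lists of $r$ closed words of lengths $n_i$. Each list carries weight at most $k^{2r}q^{-n}/(r!\prod n_i)$. Each chosen visit has a second position at the same vertex, and these positions can be specified in at most $n^{2s}$ ways.

The $g$ letters before each chosen visit repeat letters elsewhere. So at least $gs/2$ letters are copies of earlier ones, and at most $p^rq^{n-gs/2}$ lists qualify. The sum over $r$ and the $n_i$ costs a factor $n^C$. The error is at most $\sum_{s\ge1}(n^Cq^{-g/2})^s$. ∎

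### 4.2 Classical transport of intensities

Let $w(x)$ be the block with $x\in[w(x)]$. A block is *exceptional for $x$* if it belongs to $\mathcal E$ or is a subword of $x$.

**Lemma 2.** *For each edge $x$, let $\psi^0,\dots,\psi^{L+l}$ be random vectors with*
$$\psi^s=U\psi^{s+1}+\kappa^se_x,\qquad\mathbb E|\kappa^s|^2\le\sigma,\qquad\mathbb E\|\psi^s\|^2\le\Sigma .$$
*Suppose that, for some $\epsilon=Q^{-c}$, each part $I$ of each non-exceptional block $w$ satisfies*
$$\mathbb E\|\psi^s_I\|^2=(1/q+O(\epsilon))\,\mathbb E\|\psi^s_{[w]}\|^2+O(\Sigma N^{-2}).\tag{12}$$
*Then*
$$\sum_{x:\,w(x)\notin\mathcal E}\mathbb E\|(U\psi^1)_{[w(x)]}\|^2=(1+O(L\epsilon))\frac QN\sum_x\mathbb E\|\psi^L\|^2+O\bigl(Q^{16}(\sigma+N^{-1/3}\Sigma)\bigr).$$

*Proof.* Unitarity at the vertices gives $\|(U\psi)_{[w]}\|^2=\sum_e\|\psi_{[ew]}\|^2$. By (12), block intensities follow the backward walk, with a factor $1+O(\epsilon)$ per step, until an exceptional block is met.

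We first show that, for all edges $y$ and all $s\le L$,
$$\mathbb E|\psi_y^s|^2\le\Xi:=Q^9(\sigma+N^{-1/3}\Sigma).\tag{13}$$
Let $h=\lfloor2l/5\rfloor$. At most $2Q^4$ edges lie in sets $[w]$ with $w$ exceptional. From each of them there is at most one path to $y$ of any given length up to $2h$. The final segments of length less than $h$ of these paths form a tree with $O(l^2Q^4)$ nodes.

Expand $\psi^s_y$ by the recursion at every node of this tree. This gives $O(l^2Q^4)$ terms, of three kinds:

- source terms, of mean square at most $\sigma$;
- terms at depth $h$, of mean square at most $q^{-h}\Sigma$;
- amplitudes in blocks from which $h$ backward steps cannot meet an exceptional block.

For the last kind, $h$ applications of (12) bound the mean square by $Cq^{-h}\Sigma$. Minkowski's inequality gives (13).

Let $\pi_x$ be the probability that the walk from $w(x)$ meets an exceptional block at a time $1,\dots,L$. The set $\mathcal E$ contributes at most $LQ^4$ to $\sum_x\pi_x$. From the subword of $x$ at offset $i\le t$, the walk reaches $w(x)$ in $i$ steps with probability at least $1/Q$. Since $\operatorname{tr}T^r\le p$ for $r\ge1$, subwords contribute $O(LtQ^2)$. Hence $\sum_x\pi_x\le Q^5$.

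Iterate the transport relation $L$ times. By (13), removing the exceptional walks, restoring them in the main term, and omitting the sources with $w(x)\in\mathcal E$ together cost $O(Q^6\Xi)$. Equidistribution of the walk at time $L$ completes the proof. ∎

### 4.3 Proof of Theorem 1

Let $z=e^{-\eta/2}$. Write $\tilde{\mathbb E}$ for the phase average with weight $|Z|^{2k}/\mathcal P$, and $\langle\cdot\rangle$ for the average over $\mu$ with weight $|b_\mu|^2e^{-\eta|\mu|}/\mathcal P$. Let $n=|\mu|$, and let $n_w$, $n_I$ be the occupations of $[w]$ and of a part $I$. Then
$$-\partial_\eta\log\mathcal P=\langle n\rangle .$$
By (3), $\langle H\rangle=\tilde{\mathbb E}\langle H\rangle_W$ for functions of the output occupations of a good block.

*Occupations are nearly uniform.* Put $\delta_w=\max_I|qn_I-n_w|$, the maximum over the parts of $w$. Conservation gives $n_w=\sum_en_{[ew]}$. With $\mathbf E_w$ denoting the average over the backward walk from $w$,
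$$|n_w-Qn/N|\le\sum_{s=1}^L\mathbf E_w\delta_{w_s}+O(Q/N).\tag{14}$$
Proposition 2(c), and the bound $\delta_w\le CQ$ on bad blocks, yield
$$\sum_w\langle(n_w-Qn/N)^2\rangle\le CL^2\epsilon Q\langle n\rangle+Q^4.\tag{15}$$
This extends to $\eta=0$ by continuity.

*A differential equation.* Apply Lemma 2 to $\psi^s=z^sZ^kGe_x/\sqrt{\mathcal P}$. Condition (12) follows from (3) and Proposition 2(a). The identities
$$(1-z^2)G^*G=G+G^*-1,\qquad d_x\partial_{d_x}Z^k=-k(G_{xx}-1)Z^k$$
give
$$\mathbb E\|\psi^0\|^2=\frac{1-2\langle\mu_x\rangle/k}{1-e^{-\eta}} .$$
We may thus take $\sigma=1$ and $\Sigma=1+1/\eta$. The lemma becomes
$$\sum_{w\notin\mathcal E}\tilde{\mathbb E}R(W)=(1+O(L\epsilon))\,k^2e^{-L\eta}\,\frac{1-2\langle n\rangle/kN}{1-e^{-\eta}}+O\bigl(Q^{15}(1+N^{-1/3}/\eta)\bigr).\tag{16}$$

Blocks in $\mathcal E$ carry at most $kQ^4$ particles, and we may assume $Q^{16}\le N^{1/3}$. The first part of Proposition 2(b) gives
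$$\langle n\rangle\le C/\eta+CQ^{15}\qquad(\eta>0).\tag{17}$$

Let $\eta\le\eta_0:=Q^{-16}$. Integrating (17) shows $\langle e^{\eta n/2}\rangle=\mathcal P(\eta/2)/\mathcal P(\eta)\le C$, so $\langle n^2\rangle\le C/\eta^2$. By (15),
$$Q^{-1}\sum_w\langle n_w^2\rangle\le\frac C\eta\Bigl(\frac1{N\eta}+L^2\epsilon\Bigr).$$
The second part of Proposition 2(b) and (16) now give
$$-\partial_\eta\log\mathcal P=\frac{k^2}\eta\Bigl(1+O\Bigl(L^2\epsilon+\frac1{N\eta}\Bigr)\Bigr),\qquad 1/N\le\eta\le\eta_0 .\tag{18}$$

*The initial value.* Trivially $\mathcal P(2\log N)\le e^{2k}$, so (17) gives $\log\mathcal P(\eta_0/2)\le Q^{16}$. The terms $n>Q^{33}$ therefore contribute at most $\exp(Q^{16}-Q^{17}/2)$ to $\mathcal P(\eta_0)$. If $\delta_0$ is small, Lemma 1 covers all the other terms. Combining it with (11) and integrating (18), we obtain
$$\mathcal P(\zeta/N)=\alpha_k(N/\zeta)^{k^2}\bigl(1+O(N^{-c}+1/\zeta)\bigr),\qquad1\le\zeta\le N\eta_0.\tag{19}$$

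*The microscopic scale.* By (15) at $\eta=0$, some good block $w$ has $\langle(n_w/Q-n/N)^2\rangle\le N^{-c}$. For $\operatorname{Re}\zeta\ge0$ and $0\le s\le1$, let $Z^{(s)}$ be $Z(1)$ with each $d_x$ multiplied by
$$\exp\bigl(-\zeta[(1-s)/N+s1_{[w]}(x)/Q]\bigr).$$
Then $Z^{(0)}=Z(e^{-\zeta/N})$ and $Z^{(1)}=Z_w\det(1-e^{-\zeta/Q}BW)$, where $Z_w$ and the unitary matrix $W$ are taken at $z=1$. Parseval's identity gives
$$\mathbb E|Z^{(s)}|^{2k}\le\mathcal P(0),\qquad\mathbb E|\partial_s(Z^{(s)})^k|^2\le|\zeta|^2N^{-c}\mathcal P(0).$$

A plane curve whose endpoints are a distance $a$ apart has length at least $a/4$ outside the disc of radius $a/4$ about the origin. Hence $|Z^{(1)}-Z^{(0)}|^k\le C\int_0^1|\partial_s(Z^{(s)})^k|\,ds$, and
$$\mathbb E|Z^{(1)}-Z^{(0)}|^{2k}\le C|\zeta|^2N^{-c}\mathcal P(0).\tag{20}$$

Define
$$\mathcal C(\boldsymbol\zeta)=\mathbb E\prod_{j\le k}Z(e^{-\zeta_j/N})\overline{Z(e^{-\zeta_{k+j}/N})},$$
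and let $\mathcal C_Q$ be the same expression for CUE$(Q)$, with $Q$ in place of $N$. Replace each factor by its $Z^{(1)}$, using (20) and Hölder's inequality.

The average over $B$ is then covered by (6) and (7), with contractions $M,\tilde M$ acting on flavour $j$ through $-e^{-\zeta_j/Q}W$ and $-e^{-\zeta_{k+j}/Q}W$. With $Y=\mathbb E|Z_w|^{2k}$, the case $\boldsymbol\zeta=0$ gives $\mathcal P(0)\asymp YQ^{k^2}$. In general,
$$\mathcal C(\boldsymbol\zeta)=Y\Bigl[\mathcal C_Q(\boldsymbol\zeta)+O\bigl((1+|\boldsymbol\zeta|)Q^{k^2}N^{-c}\bigr)\Bigr].\tag{21}$$

To find $Y$, set all $\zeta_j=\zeta/2$, with $\zeta$ a sufficiently small power of $N$. Rescaling $\tau$ in (8) gives
$$\mathcal C_Q=(1-e^{-\zeta/Q})^{-k^2}\bigl(1+O(e^{-\zeta/4})\bigr).$$
Comparison of (19) and (21) shows that $Y=\alpha_k(N/Q)^{k^2}(1+O(N^{-c}))$.

Finally take $\zeta_j=-i\theta_j$ and $x_j=e^{i\theta_j/Q}$. The CUE formula of Conrey et al (2003) is
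$$\mathcal C_Q=\prod_{j>k}x_j^{-Q}\sum_{\substack{I\subset\{1,\dots,2k\}\\|I|=k}}\ \prod_{a\in I}\Bigl[x_a^Q\prod_{b\notin I}(1-x_b/x_a)^{-1}\Bigr].$$
This is entire in the $\theta_j$. By the maximum principle, $Q^{-k^2}\mathcal C_Q$ converges on compact sets with error $O(1/Q)$. So $(N/Q)^{k^2}\mathcal C_Q=\mathcal C_N+O(N^{k^2}/Q)$, and (21) is Theorem 1. ∎

### 4.4 Proof of Theorem 2

Here $k=1$ and $v_n=\mathbb E|a_n|^2$. Let $\tau=n/N$ stay in a compact subset of $(0,1)$. "Negligible" means smaller than every power of $1/N$.

Theorem 1 gives $\mathcal P(0)\le CN$. It also gives weak convergence of $N^{-1}\sum v_n\delta_{n/N}$ to $\alpha_1$ times Lebesgue measure on $[0,1]$. Hence, uniformly,
$$\sum_{n'\le n}(N-2n')v_{n'}=\alpha_1N^2\bigl(\tau(1-\tau)+o(1)\bigr).\tag{22}$$

*The block kernel.* For sets $\mathsf a,\mathsf b$ of $\nu$ sites, put $P(\mathsf b,\mathsf a)=\mathbb E|\det B[\mathsf b,\mathsf a]|^2$. Then
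$$\mathbb E|\operatorname{Tr}\Gamma(B)M|^2=\sum P(\mathsf b,\mathsf a)|M_{\mathsf{ab}}|^2,\qquad\binom Q\nu P=1+\sum_{n_i=\nu}s_i\,\hat\xi_i'(\mathsf b)\overline{\hat\xi_i(\mathsf a)}.$$
The functions $\hat\xi_i,\hat\xi_i'$ are polynomials of degree at most $j_i$ in the occupations, with mean square one. They are bounded by $Q^{j_i}$, by the orbit argument in Proposition 2.

Let $\phi(\mathsf a,\mathsf b)\ge0$ have row and column sums at most one. We need two facts.

(i) If $\phi$ is supported on a negligible fraction of the rows, or of the columns, then $\sum\phi P$ is negligible.

(ii) If $\nu/Q$ stays away from $0$ and $1$, then $\sum\phi P=(1+O(Q^{-1/400}))\binom Q\nu^{-1}\sum\phi$, up to a negligible error.

Since $\phi$ is a contraction on $\ell^2$, (6) disposes of the levels above a large constant $J$ in both statements. The pointwise bound then proves (i).

For (ii), we use hypercontractivity on these slices: polynomials of degree at most $J$ satisfy $\|\hat\xi\|_{L^r}\le C_{r,J}\|\hat\xi\|_{L^2}$ for every fixed $r$ (Lee and Yau 1998; see Filmus et al 2018). So $\sum_{j_i\le J}s_i|\hat\xi_i|^2$ and its primed version exceed $Q^{-1/400}$ only on a negligible fraction of sets. Cauchy–Schwarz and (i) give (ii).

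*Typical monomials.* By Hoeffding's inequality, only a negligible fraction of the $\nu$-sets have imbalance $\delta_w>\frac12Q^{2/3}$. By (3), (i) and $\mathbb E|Z_w|^2\le CN$, the monomials of $Z$ with $\delta_w>Q^{2/3}$ at some good block have negligible total weight.

The same holds for every entry $ZG_{yx}$. To see this, take $z=1-1/N$, which changes weights by bounded factors. If $x,y\notin Y_0\cup\dots\cup Y_{t-1}$, the entry is $Z_w\operatorname{Tr}\Gamma(B)M$ with $\|M\|\le N^C$. Otherwise, iterate $G=1+zUG=1+zGU$ at most $t$ times on each side to reach that case. This produces polynomially many terms and changes imbalances by $O(1)$.

Monomials of $ZG_{yx}$ violate conservation by one unit at no more than two vertices. So (14) holds for them with an additional error $O(L)$. Outside negligible weight, every monomial of $Z$ or $ZG_{yx}$ therefore satisfies
$$\bigl|n_w-Q|\mu|/N\bigr|\le Q^{3/4},\qquad\delta_w\le Q^{2/3}\qquad(w\notin\mathcal E).\tag{23}$$

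*Transport at fixed degree.* Apply Lemma 2 to the coefficient vectors $\psi^s=[z^{n-s}]\,ZGe_x$, for which $\kappa^s=a_{n-s}$. The resolvent identity of section 4.3 gives
$$\mathbb E\|\psi^s\|^2=\sum_{|\mu|\le n-s}|b_\mu|^2(1-2\mu_x).$$
So we may take $\Sigma=CN$, and $\sum_x\mathbb E\|\psi^L\|^2$ is given by (22).

To check (12), let $w$ be non-exceptional. By (3), $\psi_y^s=\operatorname{Tr}\Gamma(B)M\mathsf c_y$ for $y\in[w]$. Here $M$ does not depend on $y$ or $B$, and $\mathbb E\|M\|^2\le N^C$ by Cauchy's formula on $|z|=1-1/N$. Thus
$$\mathbb E_B|\psi^s_y|^2=\sum_{\mathsf a,\ \mathsf b\not\ni y}P(\mathsf b\cup\{y\},\mathsf a)\,|M_{\mathsf{ab}}|^2 .$$
By (23), we may restrict to sets $\mathsf b$ of size $\tau Q+O(Q^{3/4})$ and imbalance at most $2Q^{2/3}$. By (ii), we may then replace $P$ by the uniform kernel. Since $|I\setminus\mathsf b|=(1/q+O(Q^{-1/3}))(Q-|\mathsf b|)$, condition (12) follows.

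For $x,y\in[w]$ with $w\notin\mathcal E$, put $M=[z^n]Z_w\Gamma(-W)$. Then
$$a_n=\operatorname{Tr}\Gamma(B)M,\qquad(U\psi^1)_y=-\operatorname{Tr}\Gamma(B)M\mathsf c_x^*\mathsf c_y .$$
A $\nu$-set is reached by $\nu(Q-\nu+1)$ of the operators $\mathsf c_x^*\mathsf c_y$. By (23) and (ii), up to a negligible error,
$$\sum_{x,y\in[w]}\mathbb E|(U\psi^1)_y|^2=(1+o(1))\,Q^2\tau(1-\tau)\,v_n .$$

There are $(1+o(1))N/Q$ such blocks. Lemma 2 and (22) give
$$v_n=\alpha_1+o(1)+O\Bigl(Q^{15}N^{-1}\max_{0\le s\le L+l}v_{n-s}\Bigr).$$
Inserting $v_{n-s}\le CN$ first gives $v_n\le CQ^{15}$ on a slightly larger range of $\tau$. Inserting this bound in turn gives $v_n=\alpha_1+o(1)$. ∎

## 5. Explicit results

For the sawtooth map with $q$ legs one has $p=1$, and the only nonzero eigenvalue of $T$ is $1$. Theorem 2 gives $\mathbb E|a_n|^2\to1-1/q$ for every $q$. With $\ell_q(r)$ the number of Lyndon words of length $r$, the fourth moment is
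$$\mathbb E|Z(1)|^4\sim\frac{N^4}{12}\prod_{r\ge1}\Bigl[(1-q^{-r})^4(1+4q^{-r}+q^{-2r})\Bigr]^{\ell_q(r)} .$$

Tanner's binary graphs, with $N=p\,2^l$ and $p$ odd, are the refinements of $i\mapsto2i,2i+1\pmod p$. Every unitary $2\times2$ matrix with entries of equal modulus is the Fourier matrix up to edge phases. The theorems therefore apply to every quantisation of his binary transition matrices.

For $p=3$ the nonzero eigenvalues of $T$ are $1,\pm\frac12$, and $T^{(1)}=T/2$. Hence
$$\alpha_1=\frac{\frac12\cdot\frac{15}{16}}{\frac34}=\frac58,$$
which is the value $0.625$ seen in his numerical work.
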